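\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Cn}[1]{\ensuremath{\mathrm{(C_{#1})}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mth}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Global exact controllability of \textsc{1d} bilinear wave and beam equations with a single control}
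\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a vibrating string controlled by the amplitude of a potential, and a clamped beam controlled by its axial load. For these bilinear systems, exact controllability was known only near particular trajectories. We prove global exact controllability in large time, in the spaces that correspond to $L^2$ controls. For the string, we give a necessary and sufficient condition on the potentials. For the beam, parity is the only obstruction. No genericity is assumed. Following an idea of Morancey and Nersesyan, we remove the resonances by adding a constant to the control, and we chain local results by recurrence and connectedness. The branch points of the frequencies at the buckling loads show that all but countably many constants are suitable.
\end{abstract}

\tableofcontents

\section{Introduction}

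A string lying on an elastic support, whose stiffness can be modulated in time, is governed by the wave equation
\begin{equation}\label{string}
\p_t^2w-\p_x^2w+V(x)w+u(t)\mu(x)w=0,\qquad (t,x)\in(0,T)\times(0,1),
\end{equation}
with Neumann or Dirichlet conditions at both ends. Here $V$ is the stiffness at rest, $\mu$ is the profile of the modulation and $u$ is its amplitude. A clamped beam under an axial load $u$ is governed by
\begin{equation}\label{beam}
\left\{
\begin{aligned}
&\p_t^2w+\p_x^4w+u(t)\p_x^2w=0, && (t,x)\in(0,T)\times(0,1),\\
&w=\p_xw=0, && x\in\{0,1\}.
\end{aligned}
\right.
\end{equation}
Both are bilinear control systems, with state $z=(w,\p_tw)$ and one real control~$u$. The zero state can be neither left nor reached. We determine which other states can be joined.

\smallskip
The statements need a few definitions. All functions of $x$ are real-valued. To each problem we attach an exponent $s$ and a state space $X$:
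\begin{align*}
&\text{Neumann string:} && s=2, && X=\{(w_0,w_1)\in H^3\times H^2\,;\,w_i'=0\text{ at }0,1\},\\
&\text{Dirichlet string:} && s=3, && X=\{(w_0,w_1)\in H^4\times H^3\,;\,w_i=w_i''=0\text{ at }0,1\},\\
&\text{beam:} && s=\tfrac12, && X=(H^3\cap H^2_0)\times H^1_0.
\end{align*}
We say that $z_0$ \emph{can be steered to} $z_f$ in time $T$ if, for some $u\in L^2((0,T),\R)$, the solution starting from $z_0$ equals $z_f$ at time $T$. A function $f$ is \emph{symmetric} if $f(1-x)=f(x)$ and \emph{antisymmetric} if $f(1-x)=-f(x)$. Two states have the \emph{same type} if their symmetric parts are both zero or both non-zero, and the same is true of their antisymmetric parts.

\begin{mth}
Let $V\in H^{s-1}$ and $\mu\in H^s$. Assume either that $V\ge0$, or that $\mu$ does not vanish identically on any interval. Then \eqref{string} is globally exactly controllable in $X\setminus\{0\}$ if and only if
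\begin{enumerate}
\item[\rm(i)] $(\mu'(0),\mu'(1))\neq(0,0)$,
\item[\rm(ii)] $V$ and $\mu$ are not both symmetric.
\end{enumerate}
More precisely, under {\rm(i)} and {\rm(ii)}, any non-zero $z_0\in X$ can be steered to any non-zero $z_f\in X$ in every sufficiently large time. If {\rm(i)} holds and {\rm(ii)} fails, then $z_0$ can be steered to $z_f$ if and only if they have the same type.
\end{mth}

\begin{theorem}\label{T:beam}
For the beam \eqref{beam}, a state $z_0\in X$ can be steered to $z_f\in X$ if and only if $z_0$ and $z_f$ have the same type. In that case, this can be done in every sufficiently large time.
\end{theorem}

Solutions that start in $X$ stay in $X$, so these statements give the reachable sets exactly. The Main Theorem covers the free string $V=0$ with every profile, for instance $\mu(x)=x$ or $\mu(x)=x-\frac12$. It also covers potentials for which the uncontrolled string is unstable. In Theorem~\ref{T:beam}, the symmetric and antisymmetric parts are two uncoupled systems, and one control drives both of them.

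\smallskip
The study of such systems goes back to Ball, Marsden, and Slemrod~\cite{BMS}. They proved that, when the control operator is bounded on an infinite-dimensional state space, the states reachable with $L^2$ controls lie in a countable union of compact sets. Hence neither \eqref{string} nor \eqref{beam} is exactly controllable in the energy space. They also obtained approximate controllability for equations whose modes decouple, such as the hinged beam, when every mode is present in the initial state.

Local exact results were later found in smoother spaces. For the clamped beam, Beauchard~\cite{B08} used the Nash--Moser theorem to prove controllability in an $H^{5+\e}\times H^{3+\e}$ neighbourhood of one free trajectory, with $H^1_0$ controls. Beauchard and Laurent~\cite{BL} discovered a regularizing effect that permits the use of the classical inverse mapping theorem, and applied it to Schr\"odinger and nonlinear wave equations. The closest result to the Main Theorem is due to Beauchard~\cite{B11}. For the Neumann string with $V=0$ and generic $\mu$, she proved local controllability in $X$ around the constant solution when $T>2$, and showed that it fails when $T\le2$. Cannarsa, Martinez, and Urbani~\cite{CMU} extended this local theory to degenerate strings.

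The global results that we know use more controls or have a weaker conclusion. Khapalov~\cite{Kh} works with controls that may depend on $x$. Pozzoli~\cite{Poz} and Beauchard, Perrin, and Pozzoli~\cite{BPP} prove approximate controllability of wave equations on tori with several controls, and the latter paper studies the minimal time. Global exact controllability has recently been established for nonlinear Schr\"odinger equations~\cite{N26,BDR}. To our knowledge, it was open for \eqref{string} and \eqref{beam}.

\smallskip
Our strategy comes from the work of Morancey and Nersesyan~\cite{MN} on the simultaneous control of Schr\"odinger equations. To treat an arbitrary potential, they add a constant to the control. This replaces $V$ by $V+\mu$, whose spectrum is non-resonant for generic $\mu$. They then combine a local exact result with the recurrence of the free motion and with time reversal, and chain the resulting neighbourhoods along a connected set. Two facts about second order equations allow us to take this scheme further.

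First, the shift works for \emph{every} non-zero profile. After a shift by $c$, the frequencies are the square roots of analytic functions of $c$. Each has a branch point at a buckling load where all the others are regular, so they satisfy no linear relation identically in $c$. Second, the linearized system is controllable along every oscillating free trajectory in which finitely many prescribed modes are present. These trajectories fill a connected set which is easy to enter. We therefore do not need the Lyapunov step of~\cite{MN}, and we avoid the loss of regularity that comes with it.

Several other tools are borrowed. The well-posedness proof follows~\cite{BL}. The combination of a closed range property with a uniqueness argument is classical, and is applied to a bilinear problem in~\cite{DN}. The use of a recurrent drift goes back to Lobry~\cite{Lobry}, and analytic perturbations are used to avoid resonances in~\cite{MS}. Unstable strings are handled by Kapitza's averaging~\cite{Kap} and a fixed point argument of the kind used in~\cite{AS}.

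\paragraph*{Structure of the article.}
Section~\ref{S:wp} introduces an abstract equation that contains both models. In Section~\ref{S:loc}, we control it near a connected set of oscillating states, under non-resonance conditions. In Section~\ref{S:glob}, we obtain global controllability when the free motion is stable, choose the constant shift, and prove the two theorems. The spectral computations are in the Appendix.

\subsection*{Notations}

We write $H^m$ for $H^m((0,1),\R)$ and $L^2(0,T)$ for $L^2((0,T),\R)$. The space $\ell^2$ of complex sequences is regarded as a real Hilbert space. For $z=(w_0,w_1)$, we set $\bar z:=(w_0,-w_1)$.

A family $(\nu_n)$ of real numbers is \emph{separated} if $|\nu_n-\nu_m|\ge\delta$ for some $\delta>0$ and all $n\ne m$. In that case, by~\cite{MV}, for any interval $I$ and any $(c_n)\in\ell^2$,
\begin{equation}\label{MV}
\bigg|\int_I\Big|\sum_nc_ne^{i\nu_nt}\Big|^2\dd t-|I|\sum_n|c_n|^2\bigg|\le\frac{2\pi}{\delta}\sum_n|c_n|^2 .
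\end{equation}

\section{Well-posedness}\label{S:wp}

Let $A$ be a self-adjoint operator in a real Hilbert space $H$, bounded from below and with compact resolvent. We assume that its eigenvalues $\la_k$ are simple and non-zero. They are numbered increasingly, so that $\la_k>0$ if and only if $k\ge1$. The modes $k\ge1$ are called \emph{oscillating}. The modes $k\le0$ are called \emph{hyperbolic}; there are finitely many of them, possibly none. Let $(\ph_k)$ be an orthonormal basis of eigenvectors and set $\om_k:=|\la_k|^{1/2}$. For a fixed $s>0$, we put
\[
Y:=\mathcal D\big(|A|^{(s+1)/2}\big),\qquad X:=Y\times\mathcal D\big(|A|^{s/2}\big).
\]
Let $B:Y\to H$ be a bounded operator whose matrix $b_{jk}:=\lag B\ph_j,\ph_k\rag$ is symmetric. We consider
\begin{equation}\label{abs}
\ddot w+Aw+u(t)Bw=0 .
\end{equation}
For $z=(w,\dot w)\in X$, define
\[
a_k(z):=\om_k^s\big(\om_k\lag w,\ph_k\rag+i\lag\dot w,\ph_k\rag\big),\qquad\beta_k(w):=\om_k^s\lag Bw,\ph_k\rag .
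\]
The coordinates $(a_k)$ identify $X$ with $\ell^2$, and we use the corresponding norm. For $k\le0$, we also set $\xi_k:=\Re a_k+\Im a_k$ and $\eta_k:=\Re a_k-\Im a_k$. Equation~\eqref{abs} becomes
\begin{equation}\label{coord}
\left\{
\begin{aligned}
&\dot a_k=-i\om_ka_k-iu\beta_k(w), && k\ge1,\\
&\dot\xi_k=\om_k\xi_k-u\beta_k(w),\quad\dot\eta_k=-\om_k\eta_k+u\beta_k(w), && k\le0.
\end{aligned}
\right.
\end{equation}
We denote by $S(t)$ the group corresponding to $u=0$, and assume the following.
\begin{description}
\item[\Cn1] The family $(\om_k)_{k\ge1}$ is separated.
\item[\Cn2] There are a partition of $\{k\ge1\}$ into two infinite sets $\II_+,\II_-$ and continuous linear forms $\gamma_+,\gamma_-$ on $Y$ such that
\[
\sum_{\e=\pm}\ \sum_{k\in\II_\e}|\beta_k(w)-\gamma_\e(w)|^2\le C\|w\|_Y^2\quad\text{for all }w\in Y.
\]
\end{description}
In the examples, $\gamma_\pm$ are combinations of boundary traces. For a continuous function $w:I\to Y$ and $p\in\ell^2$, set
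\[
y[w,p](t):=\sum_{k\ge1}\beta_k(w(t))\Re\big(p_ke^{-i\om_kt}\big).
\]
By \Cn2, this is the sum of the two functions $\gamma_\pm(w(t))\sum_{k\in\II_\pm}\Re(p_ke^{-i\om_kt})$ and of a function bounded by $C\|w(t)\|_Y\|p\|$. Hence \Cn1 and \eqref{MV} give
\begin{equation}\label{upper}
\|y[w,p]\|_{L^2(I)}\le C_0(1+|I|)^{1/2}\|p\|\sup_{t\in I}\|w(t)\|_Y,
\end{equation}
where $C_0$ does not depend on the interval $I$.

\begin{proposition}\label{P:wp}
Assume \Cn1 and \Cn2. For any $T>0$, $z_0\in X$ and $u\in L^2(0,T)$, system \eqref{coord} has a unique solution $z\in C([0,T],X)$ with $z(0)=z_0$. The mapping $\Phi_T(u):z_0\mapsto z(T)$ is a linear isomorphism of $X$, and it has the following properties.

\smallskip
{\bf Differentiability.} The mapping $u\mapsto\Phi_T(u)z_0$ is $C^1$. Its differential at $u=0$ is obtained by solving \eqref{coord} from the zero state, with $u\beta_k(w)$ replaced by $v\beta_k(w^0)$, where $v$ is the variation of the control and $w^0(t)$ is the first component of $S(t)z_0$.

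\smallskip
{\bf Time reversibility.} If $\Phi_T(u)z_0=z_f$, then $\Phi_T(u(T-\cdot))\bar z_f=\bar z_0$.
\end{proposition}

\begin{proof}
The dual form of \eqref{upper} is
\[
\Big\|\Big(\int_Iu(t)\beta_k(w(t))e^{i\om_kt}\dd t\Big)_{k\ge1}\Big\|_{\ell^2}\le C_0(1+|I|)^{1/2}\|u\|_{L^2(I)}\sup_I\|w\|_Y .
\]
Thus the Duhamel term $D(u,z)$ of \eqref{coord} is a bounded bilinear map from $L^2(0,T)\times C([0,T],X)$ to $C([0,T],X)$. Its continuity in time follows by taking $I$ short. Splitting $[0,T]$ into intervals on which $\|u\|_{L^2}$ is small, we see that $\mathrm{Id}-D(u,\cdot)$ is invertible on $C([0,T],X)$. The solution is $(\mathrm{Id}-D(u,\cdot))^{-1}S(\cdot)z_0$, which is smooth in $u$ and has the stated differential. Time reversibility follows by changing $t$ into $T-t$ in \eqref{abs}, and it provides the inverse of $\Phi_T(u)$.
\end{proof}

In our examples, $B$ is bounded from $\mathcal D(|A|^{1/2})$ to $H$, so these solutions coincide with the usual finite energy solutions.

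\section{Local exact controllability}\label{S:loc}

\subsection{Controllability near a connected set of oscillating states}

In this section, we assume \Cn1, \Cn2 and the following conditions.
\begin{description}
\item[\Cn3] The numbers $(\om_k)_{k\ge1}$ are rationally independent, and $b_{kk}\ne0$ for $k\ge1$.
\item[\Cn4] For any $N\ge1$, there is $K$ such that the family $(\om_k+\sigma\om_j)$, indexed by $k>K$, $1\le j\le N$ and $\sigma=\pm1$, is separated.
\item[\Cn5] For every $j$, we have $(\gamma_+(\ph_j),\gamma_-(\ph_j))\ne(0,0)$. For $\e=\pm$, there is $j_\e\ge1$ such that $\gamma_\e(\ph_{j_\e})\ne0$.
\end{description}

Call two modes $j,k$ \emph{adjacent} if $b_{jk}\ne0$. By \Cn2,
\begin{equation}\label{limit}
\om_k^sb_{jk}=\beta_k(\ph_j)\longrightarrow\gamma_\e(\ph_j)\quad\text{as }k\to\infty,\ k\in\II_\e .
\end{equation}
So, if $\gamma_\e(\ph_j)\neq0$, then $j$ is adjacent to all but finitely many elements of $\II_\e$. Let $\KK_\e$ be the connected component of $j_\e$ in the adjacency graph. It contains every $j$ with $\gamma_\e(\ph_j)\ne0$. By \Cn5, every mode belongs to $\KK_+$ or to $\KK_-$. Hence the graph has one or two components.

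If $\KK$ is a union of components, the space $X_\KK:=\{z\,;\,a_k(z)=0\text{ for }k\notin\KK\}$ is preserved by every $\Phi_T(u)$ and by its inverse. The \emph{support} of $z$ is the smallest such $\KK$ with $z\in X_\KK$. It is constant along trajectories.

Fix a non-empty union of components $\KK$. Every mode has an oscillating neighbour, and all but finitely many modes of $\KK$ are adjacent to some $j_\e\in\KK$. We can therefore choose a finite set $J\subset\KK$ of oscillating modes such that
\begin{equation}\label{J}
\{j_+,j_-\}\cap\KK\subset J,\qquad\text{every $k\in\KK$ is adjacent to some $j\in J$.}
\end{equation}
We define
\[
\GG:=\{z\in X_\KK\,;\,a_k(z)=0\text{ for }k\le0,\ \ a_j(z)\ne0\text{ for }j\in J\}.
\]
This set is the product of a Hilbert space and finitely many punctured planes, so it is path connected. It is invariant under $z\mapsto\bar z$, and its elements have support $\KK$.

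\begin{theorem}\label{T:loc}
Assume \Cn1--\Cn5.
\begin{enumerate}
\item[\rm(a)] Any point of $\GG$ can be steered to any point of $\GG$ in every sufficiently large time.
\item[\rm(b)] Any $z\in X_\KK$ such that $\xi_k(z)=0$ for all $k\le0$ and $a_j(z)\ne0$ for all $j\in J$ can be steered to a point of $\GG$.
\end{enumerate}
\end{theorem}

The theorem rests on the next proposition, which is proved in Section~\ref{S:lin}.

\begin{proposition}\label{P:lin}
Assume \Cn1--\Cn5. For any $z\in\GG$, there is $T>0$ such that the differential of $u\mapsto\Phi_T(u)z$ at $u=0$ maps $L^2(0,T)$ onto $X_\KK$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:loc}]
The group $S(t)$ is isometric on the states without hyperbolic components. For such a state $z$, Dirichlet's approximation theorem, applied to more and more of the frequencies, gives times $t_n\to\infty$ with
\begin{equation}\label{rec}
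S(t_n)z\longrightarrow z\quad\text{in }X.
\end{equation}

\textit{First step.} Let $z\in\GG$. By Proposition~\ref{P:lin} and the inverse mapping theorem, $z$ can be steered in time $T$ to every point of an open ball $\mathcal B\subset X_\KK$ with centre $S(T)z$ and radius $\delta$. Switching the control off, we steer $z$ in time $T+t$ to every point of the open set $S(t)\mathcal B$. This set contains $z$ when
\[
\|S(-t)z-S(T)z\|=\|z-S(T+t)z\|<\delta .
\]
By \eqref{rec}, this holds for a non-empty open set of times $t>0$.

It follows that $z$ can be steered to every point of a neighbourhood of $z$ in~$X_\KK$. Moreover, the set of times in which $z$ can be steered to itself contains an open interval. As this set is stable under addition, it contains a half-line.

\smallskip
\textit{Second step.} Apply the first step to $\bar z$ and reverse time. We obtain an open ball $\mathcal B_z\subset X_\KK$ centred at $z$, all of whose points can be reached from $z$ and steered to $z$. A path in $\GG$ is covered by finitely many of these balls, so its endpoints can be joined by a control. Inserting a loop of any large duration proves (a).

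\smallskip
\textit{Third step.} Let $z$ be as in (b), and let $z^c\in\GG$ be its oscillating part. Since all the $\xi_k(z)$ vanish, $S(t)(z-z^c)\to0$ as $t\to+\infty$. By \eqref{rec}, $S(t)z\in\mathcal B_{z^c}$ for some $t>0$, and this proves (b).
\end{proof}

\subsection{Controllability of the linearized system}\label{S:lin}

We prove Proposition~\ref{P:lin}. Write $a_j=a_j(z)$. The first component of $S(t)z$ is
\[
w(t)=\sum_{j\ge1}\om_j^{-s-1}\Re\big(a_je^{-i\om_jt}\big)\ph_j .
\]
If $w^N$ is the sum over $j\le N$, then $\sup_t\|w(t)-w^N(t)\|_Y\to0$ as $N\to\infty$. By \eqref{coord}, the differential is, up to an isomorphism of the target space, the operator $M_T$ that sends $v\in L^2(0,T)$ to the family
\[
\int_0^Tv\,\beta_k(w)e^{i\om_kt}\dd t\quad(k\in\KK,\ k\ge1),\qquad\int_0^Tv\,\beta_k(w)e^{\pm\om_kt}\dd t\quad(k\in\KK,\ k\le0).
\]
Its adjoint acts on pairs $(p,q)$, where $p\in\ell^2$ is indexed by the oscillating modes of $\KK$, and $q=(q_k^\pm)$ is real and indexed by the hyperbolic ones. It sends $(p,q)$ to the restriction to $(0,T)$ of
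\begin{equation}\label{obs}
y(t):=y[w,p](t)+\sum_{k\le0}\beta_k(w(t))\big(q_k^+e^{\om_kt}+q_k^-e^{-\om_kt}\big).
\end{equation}
We must show that $M_T^*$ is injective with closed range for some $T$.

\smallskip
\textit{First step: high frequencies.} Set
\[
m:=\min_{j_\e\in\KK}\om_{j_\e}^{-s-1}|a_{j_\e}\gamma_\e(\ph_{j_\e})|>0,
\]
and fix $N\ge\max J$ such that $\sqrt2\,C_0\sup_t\|w(t)-w^N(t)\|_Y\le m/24$. Let $p$ be supported in $\{k>K\}$. Then $y[w^N,p]$ is a series of exponentials with frequencies $\pm\om_k\pm\om_j$, where $k>K$ and $j\le N$. The corresponding coefficients have modulus
\[
\tfrac14\om_j^{-s-1}|a_j|\,|\beta_k(\ph_j)|\,|p_k| .
\]
By \Cn4, these frequencies are separated if $K$ is large. Increasing $K$, we may assume that any $k\in\KK\cap\II_\e$ with $k>K$ satisfies $j_\e\in\KK$ and, by \eqref{limit}, $|\beta_k(\ph_{j_\e})|\ge\frac12|\gamma_\e(\ph_{j_\e})|$. The coefficient of the frequency $\om_k+\om_{j_\e}$ then has modulus at least $m|p_k|/8$. By \eqref{MV}, there is $T_1\ge1$ such that
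\[
\|y[w^N,p]\|_{L^2(0,T)}\ge\frac m{12}\sqrt T\,\|p\|\quad\text{for }T\ge T_1 .
\]
Applying \eqref{upper} to $w-w^N$, we get $\|y[w,p]\|_{L^2(0,T)}\ge\frac m{24}\sqrt T\|p\|$.

Thus, for $T\ge T_1$, the operator $M_T^*$ is bounded from below on a closed subspace of finite codimension. It has a closed range and a finite-dimensional kernel. These kernels decrease with $T$, so they are eventually constant. It remains to prove that $y=0$ on $(0,\infty)$ implies $(p,q)=0$.

\smallskip
\textit{Second step: growing terms.} For $k\in\KK$, the function $\beta_k(w(t))$ is a uniform limit of trigonometric polynomials. By \eqref{J}, it has a non-zero Fourier coefficient at some frequency $\om_j$ with $j\in J$. Hence
\begin{equation}\label{nodecay}
\limsup_{n\to\infty}\|\beta_k(w)\|_{L^2(n,n+1)}>0 .
\end{equation}
On the other hand, $\|y[w,p]\|_{L^2(n,n+1)}$ is bounded, by \eqref{upper}. Suppose that some $q_k^+$ is non-zero, and take the one with the largest $\om_k$. Multiplying the identity $y=0$ by $e^{-\om_kt}$, we contradict \eqref{nodecay}. So all the $q_k^+$ vanish.

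\smallskip
\textit{Third step: oscillating terms.} For $j,k\ge1$, consider the mean value
\[
\lim_{T\to\infty}\frac1T\int_0^Ty(t)e^{i(\om_j+\om_k)t}\dd t .
\]
The terms $q^-$ do not contribute to it. By \Cn3, the equality $\om_j+\om_k=\pm\om_l\pm\om_n$ holds only with two plus signs and $\{l,n\}=\{j,k\}$. If $a$ and $p$ have finite supports, the mean value is therefore
\[
\tfrac14b_{jj}\om_j^{-1}a_jp_j\ \text{ if }j=k,\qquad\tfrac14b_{jk}\big(\om_k^s\om_j^{-s-1}a_jp_k+\om_j^s\om_k^{-s-1}a_kp_j\big)\ \text{ if }j\ne k .
\]
Estimate \eqref{upper} extends these formulas to all $a,p\in\ell^2$. As $y=0$, all these numbers vanish. The first formula gives $p_j=0$ for $j\in J$. For any other oscillating mode $k\in\KK$, the second formula, with $j\in J$ adjacent to $k$, gives $p_k=0$.

Only the terms $q^-$ are left in \eqref{obs}. If one of them is non-zero, take the one with the smallest $\om_k$ and multiply by $e^{\om_kt}$. This contradicts \eqref{nodecay} again, and Proposition~\ref{P:lin} is proved.\hfill$\square$

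\section{Global exact controllability}\label{S:glob}

\subsection{Global exact controllability for a stable free motion}

We shall use the following observation twice.

\begin{lemma}\label{L:red}
Assume \Cn1--\Cn5. If every state with support $\KK$ can be steered to a point of $\GG$, then any two states with support $\KK$ can be joined in every sufficiently large time.
\end{lemma}

\begin{proof}
Steer $z_0$ to $g_0\in\GG$ and $\bar z_f$ to $g_f\in\GG$. By time reversibility, $\bar g_f\in\GG$ can be steered to $z_f$. Theorem~\ref{T:loc}(a) joins $g_0$ to $\bar g_f$.
\end{proof}

\begin{theorem}\label{T:stable}
Assume \Cn1--\Cn5 and $A>0$. Then $z_0\in X$ can be steered to $z_f\in X$ if and only if they have the same support $\KK$. In that case, every sufficiently large time is possible. Moreover, there are $T>0$ and $u_*\in L^2(0,T)$ such that $\Phi_T(u_*)z_0=z_f$ and the differential of $u\mapsto\Phi_T(u)z_0$ at $u_*$ is onto~$X_\KK$.
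\end{theorem}

\begin{proof}
The condition is necessary because the support is conserved. We may assume that $\KK$ is not empty.

\smallskip
\textit{First step.} Call a mode $j$ \emph{active} if $a_j\ne0$. Suppose that, for a state $z$, the mode $k$ is inactive and adjacent to an active mode $j$. Let $w(t)$ be the first component of $S(t)z$. The function $\beta_k(w(t))$ has a non-zero Fourier coefficient at the frequency $\om_j$, so it is not identically zero on some interval $(0,T)$. Take $v(t):=\beta_k(w(t))\cos(\om_kt)$. Then
\[
\frac{\mathrm d}{\mathrm d\sigma}\,a_k\big(\Phi_T(\sigma v)z\big)\Big|_{\sigma=0}=-ie^{-i\om_kT}\int_0^T\beta_k(w(t))^2\cos(\om_kt)e^{i\om_kt}\dd t\ne0,
\]
since the integral has a positive real part. For small $\sigma\ne0$, the mode $k$ is active at time $T$. By continuity, any given finite set of active modes remains active.

\smallskip
\textit{Second step.} A state with support $\KK$ has an active mode in each component of $\KK$. So every element of $J$ is joined to an active mode by a finite path in the graph. Repeating the first step along these paths, we activate all of $J$. As there is no hyperbolic mode, the state is then in $\GG$, and Lemma~\ref{L:red} applies.

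\smallskip
\textit{Third step.} To obtain $u_*$, steer $z_0$ to some $g\in\GG$, apply the zero control during the time $T'$ given by Proposition~\ref{P:lin}, and steer $S(T')g$ to $z_f$. The last part acts as an isomorphism of $X_\KK$. Hence the variations supported in the middle interval already give a surjective differential.
\end{proof}

\subsection{Adding a constant to the control}

Replacing $u$ by $u+c$ in \eqref{abs} amounts to replacing $A$ by $A+cB$, and it does not change the reachable sets. The next lemma explains why this removes the resonances.

\begin{lemma}\label{L:shift}
Let $(\la_k)$ be a countable family of real-analytic functions on $\R$, all positive on an open interval $I$. Assume that each of them takes a negative value, and that no two of them have a common zero. Then, for all $c\in I$ outside a countable set, the numbers $\pi$ and $\sqrt{\la_k(c)}$ are rationally independent, and $\la_k'(c)\ne0$ for all $k$.
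\end{lemma}

\begin{proof}
No $\la_k$ is constant, so each $\la_k'$ has isolated zeros. There are countably many rational relations. By analyticity, it is enough to prove that
\[
f:=r_0\pi+\sum_{k=1}^nr_k\sqrt{\la_k},\qquad r_n\ne0,
\]
cannot vanish identically on $I$. Suppose that it does. Since $\la_n$ changes sign, it has a real zero $c_*$ of odd order. The functions $\la_1,\dots,\la_n$ are holomorphic in a connected complex neighbourhood of a segment joining a point of $I$ to $c_*$. Continue their square roots along a path that avoids their zeros and ends close to $c_*$, and then once around $c_*$. The identity $f=0$ persists along the way. The last loop changes the sign of $\sqrt{\la_n}$. It leaves the other roots unchanged, because $\la_k(c_*)\ne0$ for $k\ne n$. Subtracting the identities before and after the loop, we get $2r_n\sqrt{\la_n}=0$, which is absurd.
\end{proof}

The two propositions below are derived from this lemma in the Appendix. In both, $H=L^2$, and the space $X$ of Section~\ref{S:wp} is the one given in the Introduction.

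\begin{proposition}\label{P:string}
Let $V\in H^{s-1}$ and $\mu\in H^s$ satisfy {\rm(i)}. Every non-empty open interval contains a number $c$ such that $A=-\p_x^2+V+c\mu$ has simple non-zero eigenvalues, and $A$ and $B=\mu$ satisfy \Cn1--\Cn5. Moreover, $c$ can be chosen so that the adjacency graph is connected if {\rm(ii)} holds. If {\rm(ii)} fails, the components are the symmetric modes and the antisymmetric modes.
\end{proposition}

\begin{proposition}\label{P:beam}
There is $c\in\R$ such that $A=\p_x^4+c\,\p_x^2$, with clamped boundary conditions, is positive with simple eigenvalues, and $A$ and $B=\p_x^2$ satisfy \Cn1--\Cn5. The components of the adjacency graph are the symmetric modes and the antisymmetric modes.
\end{proposition}

Theorem~\ref{T:beam} follows at once from Proposition~\ref{P:beam} and Theorem~\ref{T:stable}.

\subsection{Proof of the Main Theorem}

\textit{First step: necessity.} If (ii) fails, the equation commutes with the reflection $x\mapsto1-x$, so the type of the state is conserved. If (i) fails, then $(w_0,w_1)\mapsto(0,\mu w_0)$ is bounded on $X$. Indeed, at the endpoints, $(\mu w_0)'=\mu'w_0$ in the Neumann case and $(\mu w_0)''=2\mu'w_0'$ in the Dirichlet case. By the theorem of Ball, Marsden, and Slemrod recalled in the Introduction~\cite[Theorem~3.6]{BMS}, every reachable set lies in a countable union of compact sets. By Baire's theorem, it cannot contain $X\setminus\{0\}$.

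From now on, we assume (i).

\smallskip
\textit{Second step: an auxiliary string.} There is $\kappa>0$ such that
\begin{equation}\label{pos}
-\p_x^2+V+\kappa\mu^2>0 .
\end{equation}
If $V\ge0$, any $\kappa>0$ is suitable, since $\mu\not\equiv0$. In the other case, suppose that \eqref{pos} fails for all $\kappa$. Then the normalized ground states $\psi_\kappa$ satisfy
\[
\|\psi_\kappa'\|_{L^2}^2+\kappa\|\mu\psi_\kappa\|_{L^2}^2\le\|V\|_{L^\infty}.
\]
Along a sequence $\kappa\to\infty$, they converge uniformly to some $\psi\ne0$ with $\mu\psi=0$. So $\mu$ vanishes on an interval, contrary to our assumption.

We call \emph{auxiliary system} equation \eqref{string} with $V$ replaced by $V+\kappa\mu^2$. It satisfies (ii) if and only if the original system does. By \eqref{pos} and Proposition~\ref{P:string} with $c$ close to $0$, Theorem~\ref{T:stable} applies to it.

We also apply Proposition~\ref{P:string} to the original system, for which $A$ may have negative eigenvalues. Below, $a_j$, $\xi_k$, $J$ and $\GG$ refer to this operator~$A$. The non-zero spaces $X_\KK$ are the same for the two systems. They are $X$ and, if (ii) fails, its symmetric and antisymmetric subspaces.

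Let $z_0\ne0$ have support $\KK$, and let $\xi$ be the vector of the coordinates $\xi_k$ with $k\in\KK$, $k\le0$. By Lemma~\ref{L:red} and Theorem~\ref{T:loc}(b), it suffices to steer $z_0$, with the original system, to a state satisfying
\begin{equation}\label{goal}
\xi=0,\qquad a_j\ne0\quad\text{for }j\in J .
\end{equation}

Fix $z_*\in\GG$. Let $F(v)$ be the state at time $T$ of the auxiliary system, with initial state $z_0$ and control $v$. By Theorem~\ref{T:stable}, there are $T$ and $v_*$ such that $F(v_*)=z_*$ and $\mathrm dF(v_*)$ is onto $X_\KK$. Thus $\xi\circ F$ is a submersion at $v_*$, with value $0$. There are $\rho>0$ and a continuous family of controls $v_\theta$, indexed by the finite-dimensional ball $|\theta|\le\rho$, such that
\begin{equation}\label{section}
\xi(F(v_\theta))=\theta,\qquad|a_j(F(v_\theta))|\ge\tfrac12|a_j(z_*)|\quad\text{for }j\in J .
\end{equation}

\smallskip
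\textit{Third step: averaging.} Let $U_n(t):=\sqrt{2\kappa}\sin(2\pi nt/T)$. Denote by $F_n(\theta)\in X_\KK$ the state at time $T$ of the original system \eqref{string}, with initial state $z_0$ and control $u=v_\theta+U_n'$. We claim that
\begin{equation}\label{aver}
\sup_{|\theta|\le\rho}\|F_n(\theta)-F(v_\theta)\|_{H^1\times L^2}\longrightarrow0\quad\text{as }n\to\infty .
\end{equation}
The function $\chi:=\p_tw+U_n\mu w$ equals $\p_tw$ at $t=0$ and $t=T$, and
\begin{equation}\label{gauge}
\left\{
\begin{aligned}
\p_tw&=\chi-U_n\mu w,\\
\p_t\chi&=\p_x^2w-Vw-v_\theta\mu w+U_n\mu\chi-U_n^2\mu^2w .
\end{aligned}
\right.
\end{equation}
In the energy space, this has the form $\dot\zeta=\mathcal A\zeta+\sum_{i=1}^3u_i\mathcal B_i\zeta$. Here $\mathcal A$ generates a group, the operators $\mathcal B_i$ are bounded, and $(u_1,u_2,u_3)=(v_\theta,U_n,U_n^2)$.

If $\theta_n\to\theta$, the controls $u^n:=(v_{\theta_n},U_n,U_n^2)$ converge weakly in $L^2$ to $u^\infty:=(v_\theta,0,\kappa)$. With the controls $u^\infty$, system \eqref{gauge} is the auxiliary system; let $\zeta$ be its solution. Since $\zeta$ is continuous,
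\[
\int_0^te^{(t-t')\mathcal A}(u_i^n-u_i^\infty)(t')\,\mathcal B_i\zeta(t')\dd t'\longrightarrow0
\]
uniformly on $[0,T]$. Gronwall's inequality gives $F_n(\theta_n)\to F(v_\theta)$ in $H^1\times L^2$. This proves \eqref{aver}, by compactness of the ball.

\smallskip
\textit{Fourth step: conclusion.} The coordinates $\xi$ and $a_j$ are continuous on $H^1\times L^2$. By \eqref{section} and \eqref{aver}, for large $n$ we have $a_j(F_n(\theta))\ne0$ for all $j\in J$ and $|\theta|\le\rho$, and the continuous map $\theta\mapsto\theta-\xi(F_n(\theta))$ sends the ball $|\theta|\le\rho$ into itself. By Brouwer's theorem, this map has a fixed point $\theta$. The state $F_n(\theta)$ satisfies \eqref{goal}, and the Main Theorem is proved.\hfill$\square$

\section{Appendix}

We use the following fact from analytic perturbation theory~\cite[Chapter~VII]{Kato}. Suppose that $B$ is symmetric and bounded relative to $A$ with relative bound zero, and that the eigenvalues of $A+cB$ are simple for every $c\in\R$. Then, numbered increasingly, they are real-analytic on $\R$, and $\la_k'(c)=\lag B\ph_k,\ph_k\rag$.

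\subsection{Proof of Proposition~\ref{P:string}}

For $x=0,1$, let $\tau_x(w):=w(x)$ in the Neumann case and $\tau_x(w):=w'(x)$ in the Dirichlet case. By uniqueness for ordinary differential equations, $\tau_0$ and $\tau_1$ vanish on no eigenfunction, and the eigenvalues of $-\p_x^2+V+c\mu$ are simple for every $c$. We normalize the eigenfunctions by $\tau_0(\ph_k)>0$.

\smallskip
\textit{First step: choice of $c$.} The function $\mu$ has a strict sign on some interval. By the min-max principle, with test functions supported there, each eigenvalue tends to $-\infty$ as $c\to+\infty$ or as $c\to-\infty$. In particular, $0$ is an eigenvalue for only countably many $c$. So the given interval contains an open interval $I$ on which no eigenvalue vanishes. The eigenvalues that are positive on $I$ satisfy the hypotheses of Lemma~\ref{L:shift}, since two distinct eigenvalues are never equal.

We choose $c\in I$ outside the exceptional set. Then \Cn3 holds, and $\pi$ is rationally independent of the $\om_k$, $k\ge1$. If (ii) holds, $W:=V+c\mu$ is symmetric for at most one value of $c$, and we avoid that value too. As $W\in H^{s-1}$, the space $X$ of Section~\ref{S:wp} is the one given in the Introduction.

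\smallskip
\textit{Second step: Conditions \Cn1 and \Cn4.} The classical asymptotic formulas~\cite{FY,PT} state that, for some $k_0\in\Z$,
\begin{equation}\label{asym}
\begin{gathered}
\om_k=(k+k_0)\pi+O(k^{-1}),\qquad\om_k^{2-s}\tau_0(\ph_k)=\sqrt2+O(k^{-1}),\\
\om_k^{2-s}\tau_1(\ph_k)=(-1)^{k+k_0}\sqrt2+O(k^{-1}).
\end{gathered}
\end{equation}
The first one gives \Cn1. It also gives \Cn4, because the numbers $\pm\om_1,\dots,\pm\om_N$ are distinct modulo $\pi$.

\smallskip
\textit{Third step: Conditions \Cn2 and \Cn5.} For $w\in Y$, set $h:=(-\p_x^2+W)(\mu w)\in H^{s-2}$. Let $k\ge1$. In the Neumann case, Green's formula gives
\[
\om_k^2\lag\mu w,\ph_k\rag=\big[\mu'w\,\ph_k\big]_0^1+\lag h,\ph_k\rag .
\]
In the Dirichlet case, $\om_k^2\lag\mu w,\ph_k\rag=\lag h,\ph_k\rag$, and $h=-2\mu'w'$ at the endpoints. Write $h=\tilde h+l$, with $\tilde h\in H^1_0=\mathcal D(|A|^{1/2})$ and $l$ affine. Green's formula for $l$ gives
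\[
\om_k^3\lag\mu w,\ph_k\rag=2\om_k^{-1}\big[\mu'w'\ph_k'\big]_0^1+\om_k^{-1}\lag Wl,\ph_k\rag+\om_k\lag\tilde h,\ph_k\rag .
\]
In both cases, the terms other than the bracket form sequences whose $\ell^2$ norms are at most $C\|w\|_Y$. By \eqref{asym}, Condition \Cn2 holds with
\[
\II_\pm:=\{k\ge1\,;\,(-1)^{k+k_0}=\pm1\},\qquad\gamma_\pm:=\sqrt2\,(s-1)\big(\pm\mu'(1)\tau_1-\mu'(0)\tau_0\big).
\]
By (i), the forms $\gamma_+$ and $\gamma_-$ cannot both vanish on an eigenfunction. If $\gamma_\e$ vanished on every $\ph_j$ with $j\ge1$, it would be continuous for the $L^2$ norm. This is false for a non-trivial combination of boundary traces. Hence \Cn5 holds.

\smallskip
\textit{Fourth step: the components.} Suppose that $\KK_+\ne\KK_-$. Then $\gamma_+(\ph_j)\gamma_-(\ph_j)=0$ for every $j$, that is,
\[
|\mu'(1)\tau_1(\ph_j)|=|\mu'(0)\tau_0(\ph_j)| .
\]
Letting $j\to\infty$ and using \eqref{asym} and (i), we get $|\mu'(0)|=|\mu'(1)|\ne0$. Therefore $|\tau_1(\ph_j)|=|\tau_0(\ph_j)|$ for every $j$.

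By Marchenko's uniqueness theorem~\cite{FY,PT}, a potential is determined by the eigenvalues $\la_j$ and the numbers $|\tau_0(\ph_j)|$. These data are the same for $W(x)$ and $W(1-x)$, so $W$ is symmetric. By our choice of $c$, this is impossible under (ii).

If (ii) fails, every eigenfunction is symmetric or antisymmetric, and modes of different parities are not adjacent. As there are at most two components, they are the two parity classes.\hfill$\square$

\subsection{Proof of Proposition~\ref{P:beam}}

The operator $A_c:=\p_x^4+c\,\p_x^2$ has domain $H^4\cap H^2_0$ and quadratic form $\|w''\|_{L^2}^2-c\|w'\|_{L^2}^2$ on $H_0^2$. It preserves the symmetric and the antisymmetric functions. We write $\hat x:=x-\frac12$.

\smallskip
\textit{First step: choice of $c$.} In each parity class, the solutions of $\ph''''+c\ph''=\la\ph$ form a two-dimensional space. Let $\varrho$ be a complex root of $\varrho^4+c\varrho^2=\la$. Then $\cosh(\varrho\hat x)$ and $\varrho^{-1}\sinh(\varrho\hat x)$ are solutions, the latter being $\hat x$ if $\varrho=0$. Neither of them has a double zero. So, for every $c\in\R$, the eigenvalues are simple within each class, and they are real-analytic in $c$. By the min-max principle, each of them tends to $-\infty$ as $c\to+\infty$. All of them are positive for $c$ near $0$.

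If $0$ is an eigenvalue, then $c=4\vartheta^2$ with $\vartheta>0$. A symmetric element of the kernel is a combination of $1$ and $\cos(2\vartheta\hat x)$, which forces $\sin\vartheta=0$. An antisymmetric one is a combination of $\hat x$ and $\sin(2\vartheta\hat x)$, which forces $\sin\vartheta=\vartheta\cos\vartheta$. These two conditions are incompatible, so no two eigenvalues have a common zero.

Lemma~\ref{L:shift} now provides $c$ near $0$ such that $A=A_c$ is positive and \Cn3 holds. In particular, the spectrum of $A$ is simple. By Grisvard's description of interpolation spaces~\cite{Gr}, we have $\mathcal D(A^{1/4})=H^1_0$ and $\mathcal D(A^{3/4})=H^3\cap H^2_0$.

\smallskip
\textit{Second step: the eigenfunctions.} For an eigenvalue $\la=\om^2$, define $\alpha,\nu>0$ by $\alpha\nu=\om$ and $\nu^2-\alpha^2=c$. A symmetric eigenfunction is a multiple of
\[
\ph=\cos(\nu\hat x)-\cos\tfrac\nu2\,\frac{\cosh(\alpha\hat x)}{\cosh\frac\alpha2},\qquad\text{where}\quad\tan\tfrac\nu2=-\tfrac\alpha\nu\tanh\tfrac\alpha2,
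\]
and then $\ph''(1)=-(\alpha^2+\nu^2)\cos\frac\nu2$ and $\ph'''(1)=\nu(\alpha^2+\nu^2)\sin\frac\nu2$. An antisymmetric eigenfunction is a multiple of
\[
\ph=\sin(\nu\hat x)-\sin\tfrac\nu2\,\frac{\sinh(\alpha\hat x)}{\sinh\frac\alpha2},\qquad\text{where}\quad\tan\tfrac\nu2=\tfrac\nu\alpha\tanh\tfrac\alpha2,
\]
and then $\ph''(1)=-(\alpha^2+\nu^2)\sin\frac\nu2$ and $\ph'''(1)=-\nu(\alpha^2+\nu^2)\cos\frac\nu2$. In both cases, $\tan\frac\nu2$ is finite and non-zero, so $\ph''(1)\ne0$.

As $\nu\to\infty$, the right-hand sides of the two equations for $\nu$ are $\mp1+O(\nu^{-2})$, and their derivatives tend to $0$. So the large roots are $\nu=(n+\frac12)\pi+O(n^{-2})$, with exactly one root for each large $n$, and the two parities alternate. Since $\om=\nu^2+O(1)$, we get $\om_{k+1}-\om_k\to\infty$. This gives \Cn1 and \Cn4.

Finally, $\|\ph\|_{L^2}^2=\frac12+O(\nu^{-1})$. For a suitable choice of signs, the normalized eigenfunctions therefore satisfy
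\begin{equation}\label{asymbeam}
\om_k^{-3/2}\ph_k'''(1)=2+O(k^{-1}),\qquad\om_k^{-3/2}\ph_k''(1)=O(k^{-1}).
\end{equation}

\smallskip
\textit{Third step: Conditions \Cn2 and \Cn5.} For $w\in Y$, write $w''=\tilde h+l$, with $\tilde h\in H^1_0=\mathcal D(A^{1/4})$ and $l$ affine. Integration by parts gives $\om_k^2\lag l,\ph_k\rag=[l\ph_k'''-l'\ph_k'']_0^1$. Hence
\[
\beta_k(w)=\om_k^{-3/2}\big[w''\ph_k'''-l'\ph_k''\big]_0^1+\om_k^{1/2}\lag\tilde h,\ph_k\rag .
\]
Let $\II_+$ and $\II_-$ be the sets of symmetric and antisymmetric modes. For $k\in\II_\pm$, we have $\ph_k'''(0)=\mp\ph_k'''(1)$ and $\ph_k''(0)=\pm\ph_k''(1)$. By \eqref{asymbeam}, Condition \Cn2 holds with
\[
\gamma_\pm(w):=2\big(w''(1)\pm w''(0)\big).
\]
For $j\in\II_\pm$, we have $\gamma_\pm(\ph_j)=4\ph_j''(1)\ne0$. This proves \Cn5 and the inclusions $\II_\pm\subset\KK_\pm$. As $\p_x^2$ preserves parity, no element of $\II_+$ is adjacent to an element of $\II_-$. Thus $\KK_\pm=\II_\pm$.\hfill$\square$

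\section*{Conclusion and open problems}

We have described the reachable sets of the clamped beam under an axial load, and characterized global exact controllability of the bilinear string. In both cases there is one $L^2$ control, no generic assumption, and no loss of regularity. A constant shift of the control makes the frequencies rationally independent. The linearized system is then controllable along a connected family of recurrent motions, and every non-zero state can be brought to such a family.

Several questions remain. Our control time depends on the two states. It cannot be arbitrarily small for the string, because waves travel at finite speed, but we do not know whether one time suffices for all pairs of states. The assumption on $V$ and $\mu$ in the Main Theorem is used only to obtain \eqref{pos}; we do not treat profiles that vanish on an interval where $V$ is so negative that \eqref{pos} fails for every $\kappa$. When $\mu'(0)=\mu'(1)=0$, controllability may still hold in a smoother space. Finally, nonlinear equations would require a substitute for the recurrence property \eqref{rec}.

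\begin{thebibliography}{99}

\bibitem{AS}
A.~A. Agrachev and A.~V. Sarychev.
\newblock Navier--Stokes equations: controllability by means of low modes forcing.
\newblock {\em J. Math. Fluid Mech.}, 7(1):108--152, 2005.

\bibitem{BMS}
J.~M. Ball, J.~E. Marsden, and M.~Slemrod.
\newblock Controllability for distributed bilinear systems.
\newblock {\em SIAM J. Control Optim.}, 20(4):575--597, 1982.

\bibitem{B08}
K.~Beauchard.
\newblock Local controllability of a one-dimensional beam equation.
\newblock {\em SIAM J. Control Optim.}, 47(3):1219--1273, 2008.

\bibitem{B11}
K.~Beauchard.
\newblock Local controllability and non-controllability for a 1{D} wave equation with bilinear control.
\newblock {\em J. Differential Equations}, 250(4):2064--2098, 2011.

\bibitem{BL}
K.~Beauchard and C.~Laurent.
\newblock Local controllability of 1{D} linear and nonlinear {S}chr\"odinger equations with bilinear control.
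\newblock {\em J. Math. Pures Appl. (9)}, 94(5):520--554, 2010.

\bibitem{BPP}
K.~Beauchard, T.~Perrin, and E.~Pozzoli.
\newblock Approximate controllability of a bilinear wave equation and minimum time.
\newblock Preprint, arXiv:2601.19544, 2026.

\bibitem{BDR}
R.~Buffe, A.~Duca, and T.~Robert.
\newblock Low-regularity evolution and control for the nonlinear {S}chr\"odinger equation with singular bilinear interactions.
\newblock Preprint, arXiv:2611.33122, 2026.

\bibitem{CMU}
P.~Cannarsa, P.~Martinez, and C.~Urbani.
\newblock Bilinear control of a degenerate hyperbolic equation.
\newblock {\em SIAM J. Math. Anal.}, 55(6):6517--6553, 2023.

\bibitem{DN}
A.~Duca and V.~Nersesyan.
\newblock Local exact controllability of the 1{D} nonlinear {S}chr\"odinger equation in the case of {D}irichlet boundary conditions.
\newblock arXiv:2202.08723, 2022.

\bibitem{FY}
G.~Freiling and V.~Yurko.
\newblock {\em Inverse Sturm--Liouville problems and their applications}.
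\newblock Nova Science, Huntington, NY, 2001.

\bibitem{Gr}
P.~Grisvard.
\newblock Caract\'erisation de quelques espaces d'interpolation.
\newblock {\em Arch. Rational Mech. Anal.}, 25:40--63, 1967.

\bibitem{Kap}
P.~L. Kapitza.
\newblock Dynamic stability of a pendulum with an oscillating point of suspension.
\newblock {\em Zh. Eksp. Teor. Fiz.}, 21:588--597, 1951.

\bibitem{Kato}
T.~Kato.
\newblock {\em Perturbation theory for linear operators}.
\newblock Springer, Berlin, second edition, 1976.

\bibitem{Kh}
A.~Y. Khapalov.
\newblock {\em Controllability of partial differential equations governed by multiplicative controls}, volume 1995 of {\em Lecture Notes in Mathematics}.
\newblock Springer, Berlin, 2010.

\bibitem{Lobry}
C.~Lobry.
\newblock Controllability of nonlinear systems on compact manifolds.
\newblock {\em SIAM J. Control}, 12:1--4, 1974.

\bibitem{MS}
P.~Mason and M.~Sigalotti.
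\newblock Generic controllability properties for the bilinear {S}chr\"odinger equation.
\newblock {\em Comm. Partial Differential Equations}, 35(4):685--706, 2010.

\bibitem{MV}
H.~L. Montgomery and R.~C. Vaughan.
\newblock Hilbert's inequality.
\newblock {\em J. London Math. Soc. (2)}, 8:73--82, 1974.

\bibitem{MN}
M.~Morancey and V.~Nersesyan.
\newblock Simultaneous global exact controllability of an arbitrary number of 1{D} bilinear {S}chr\"odinger equations.
\newblock {\em J. Math. Pures Appl. (9)}, 103(1):228--254, 2015.

\bibitem{N26}
V.~Nersesyan.
\newblock Small-time global exact controllability of nonlinear {S}chr\"odinger equations on the circle with bilinear controls.
\newblock Preprint, arXiv:2611.29575, 2026.

\bibitem{PT}
J.~P\"oschel and E.~Trubowitz.
\newblock {\em Inverse spectral theory}.
\newblock Academic Press, Boston, MA, 1987.

\bibitem{Poz}
E.~Pozzoli.
\newblock Small-time global approximate controllability of bilinear wave equations.
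\newblock {\em J. Differential Equations}, 388:421--438, 2024.

\end{thebibliography}
\end{document}
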